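\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\newtheorem{Conjecture}{Conjecture}

\title{Plane Waves, Random Covers and QUE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\em Abstract:} Brooks conjectured that $o(1/\log r)$-quasimodes on a compact hyperbolic surface $M$ satisfy Quantum Unique Ergodicity. We prove this statement for quasimodes on the universal cover, tested against observables on $M$, and then transfer it to compact settings. On a random cover of degree $n$ it holds, with high probability, for all new quasimodes with $r\le n^{1/3-\epsilon}$; in particular {\em every} new eigenfunction in this range equidistributes over $M$, with a power saving. On $M$ itself it holds for all quasimodes of suitable random flat bundles of rank $(\log r)^{O(1)}$. In each case the threshold $1/\log r$ is sharp. The conjecture for the trivial bundle on a fixed surface remains open.

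\section{Introduction}\label{Intro}

Let $M=\Gamma\backslash\mathbb{H}$ be a closed oriented hyperbolic surface, and write the eigenvalues of $-\Delta$ as $\frac14+r^2$. A normalized function $\psi$ has a microlocal lift
$$\mu_\psi: f\in C^\infty(S^*M)\mapsto\langle Op(f)\psi,\psi\rangle ,$$
and a sequence of functions satisfies {\bf Quantum Unique Ergodicity} (QUE) if its lifts converge to the Liouville probability measure $\mu_L$. Rudnick and Sarnak \cite{RS} conjectured that eigenfunctions do so as $r\to\infty$. This is known for Hecke eigenfunctions on arithmetic surfaces \cite{Lin, BL}. On a general surface the limits have positive entropy \cite{Ana} and full support \cite{DJ}, but the conjecture is open; see the survey \cite{Non}.

Following \cite{Br1}, call $\psi$ an {\bf $\omega$-quasimode} with parameter $r$ if
$$\|(\Delta+\tfrac14+r^2)\psi\|\le r\omega\|\psi\| .$$
For each $\epsilon>0$ there are $(\epsilon/\log r)$-quasimodes that scar on a closed geodesic \cite{Br2, EN}. Brooks proposed that this is the exact threshold, and verified the analogous statement for Eisenstein series on the modular surface.

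\begin{Conjecture}[\cite{Br1}]\label{conj}
On a compact hyperbolic surface, QUE holds for every sequence of $o(1/\log r)$-quasimodes.
\end{Conjecture}

The difficulty is that a window of width $o(1/\log r)$ involves propagation for an unbounded multiple of the Ehrenfest time $\log r$. At such times many geodesics contribute to the propagator, and one has to rule out their constructive interference.

\vspace{.2in}

We study the same question with coefficients. For a unitary representation $\rho$ of $\Gamma$ on a Hilbert space $V$, let $L^2(M,\rho)$ be the space of functions $\psi:\mathbb{H}\to V$ with $\psi(\gamma z)=\rho(\gamma)\psi(z)$ and $\|\psi\|^2=\int_M|\psi|^2<\infty$. We have three cases in mind.
\begin{itemize}
\item For the regular representation $\lambda$ we get $L^2(\mathbb{H})$.
\item A homomorphism $\Gamma\to S_n$ defines a cover $M_n\to M$ of degree $n$. Composing with the standard $(n-1)$-dimensional representation of $S_n$, we get the {\bf new} functions on $M_n$: those with sum zero on every fibre. A {\bf random cover} is given by a uniformly random homomorphism.
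\item For $\rho:\Gamma\to U(N)$ we get the sections of a flat bundle of rank $N$.
\end{itemize}
Differential operators on $M$ act on all of these spaces, and so does $Op(f)$ if its kernel is supported near the diagonal. Thus $\mu_\psi$ is always a distribution on $S^*M$. For a cover, it is the push-forward to the base of the usual lift.

Put $L=-\Delta-\frac14$. For $E\ge-\frac14$ and $0<\omega\le\frac12$, write $r=\sqrt{\max(E,0)}$, and let $\mathcal{W}_\rho(E,\omega)\subset L^2(M,\rho)$ be the spectral subspace on which
$$|L-E|\le\omega(1+r).$$
Set
$$\kappa=\kappa(E,\omega)=\begin{cases}\sqrt{\omega\log\frac{1+r}{\omega}} & r\ge2,\\ \omega^{1/5} & r<2.\end{cases}$$
For a differential operator $A$ of order $\le m$ on $M$, let $\bar A$ be its average over the isometries of $\mathbb{H}$ (see section~\ref{plane}). This is a polynomial in $\Delta$, whose principal symbol on $S^*M$ is the Liouville average of that of $A$. If $A$ is multiplication by a function, then $\bar A$ is the mean value of the function. The estimate we are after is
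\begin{equation}\label{main}
|\langle(A-\bar A)\psi,\psi\rangle|\le C\|A\|_{C^k}(1+r)^m\,\kappa(E,\omega)\,\|\psi\|^2\quad\text{for all }\psi\in\mathcal{W}_\rho(E,\omega).
\end{equation}
Here $\|A\|_{C^k}$ is the $C^k$ norm of the coefficients. Throughout, $k$ and the constants $C,c>0$ depend only on $M$ and $m$.

Our results are as follows.

\begin{Theorem}[The plane]\label{thm plane}
On $L^2(\mathbb{H})$, the estimate (\ref{main}) holds for all $A$, $E$ and $\omega$.
\end{Theorem}

\begin{Theorem}[Random covers]\label{thm covers}
Let $0<\epsilon<\frac13$. There is $\alpha=\alpha(M,\epsilon)>0$ such that for each $m$ the following holds with probability at least $1-Cn^{-\epsilon}$. The new functions on a random cover of degree $n$ satisfy (\ref{main}), simultaneously for all $A$ of order $\le m$ and all
$$r\le n^{1/3-\epsilon},\qquad \omega\ge n^{-\alpha}.$$
\end{Theorem}

\begin{Theorem}[Flat bundles]\label{thm bundles}
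There is $\alpha=\alpha(M)>0$, and for each $N$ a random homomorphism $\rho:\Gamma\to U(N)$, such that for each $m$ and all large $N$ the following holds with probability at least $1-\exp(-N^\alpha)$. The estimate (\ref{main}) is valid on $L^2(M,\rho)$, simultaneously for all $A$ of order $\le m$ and all
$$r\le\exp(N^\alpha),\qquad\omega\ge N^{-2\alpha}.$$
\end{Theorem}

An eigenfunction lies in windows of every width. So these theorems give QUE for each individual eigenfunction in the stated ranges, with a power saving in $n$ or $N$, whatever the multiplicities may be. For quasimodes they give the conclusion of Conjecture~\ref{conj}.

\begin{Corollary}\label{cor QUE}
In each of Theorems~\ref{thm covers} and \ref{thm bundles} there are events $\Omega_n$, indexed by the degree or the rank and of probability tending to $1$, with the following property. Let $n_j\to\infty$ and $\rho_j\in\Omega_{n_j}$, and let $\psi_j\in L^2(M,\rho_j)$ be normalized $o(1/\log r_j)$-quasimodes, with $r_j\to\infty$ in the range of the theorem. Then $\mu_{\psi_j}\to\mu_L$.
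\end{Corollary}

At lower energies the equidistribution is even pointwise.

\begin{Corollary}\label{cor pointwise}
There is $\beta=\beta(M)>0$ such that, with probability tending to $1$, every normalized new eigenfunction $\phi$ on a random cover $M_n$ with eigenvalue at most $n^\beta$ satisfies
$$\sup_{x\in M}\Big|\,Area(M)\sum_{y\mapsto x}|\phi(y)|^2-1\Big|\le n^{-\beta}.$$
\end{Corollary}

We stress what is not proved. The eigenfunctions on $M_n$ that are lifted from $M$ are excluded, since for them the question is the original conjecture. The observables come from the base. And the degree or rank must grow with $r$, although in Theorem~\ref{thm bundles} a power of $\log r$ is enough.

\vspace{.2in}

Equidistribution of the push-forward from a cover is known in number theory as QUE in the level aspect. It was conjectured for holomorphic newforms in \cite{KMV} and proved for them in \cite{Nel, NPS}, using $L$-functions. Without arithmetic, the large-volume theory of Anantharaman-Le Masson \cite{ALM} and Le Masson-Sahlsten \cite{LS}, and its recent extensions \cite{AS, HLMSU}, give quantum ergodicity. Those results allow general observables, but concern almost all eigenfunctions in a fixed range of energies. For random regular graphs there are results on every eigenvector \cite{BHY}, which rest on local laws for the Green's function. We know of no earlier theorem of this kind for random hyperbolic surfaces.

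The proofs have two parts. The first is the observation that a good quasimode on $\mathbb{H}$ resembles the plane wave $y^{1/2+ir}$ from which the Eisenstein series is built: it is almost constant along horizontal horocycles. Define unitary operators on $L^2(\mathbb{H})$ by
$$U_tf(x+iy)=f(x+ty+iy).$$

\begin{Lemma}\label{invariance}
If $f\in L^2(\mathbb{H})$ has $\sqrt L$-spectrum in an interval $I\subset[0,r]$, then
$$\|U_tf-f\|^2\le C\,|I|\,\log\big(2+|t|(1+r)\big)\,\|f\|^2 .$$
\end{Lemma}

This is a smoothing estimate of Kato type. Since long horocycles equidistribute in $S^*M$, it leads quickly to Theorem~\ref{thm plane}.

The argument singles out the boundary point $\infty$, so it makes no sense on a compact quotient. Its conclusion, however, can be written as the negativity of one $\Gamma$-invariant operator whose kernel has {\em bounded} range. The second part of the proof transfers this inequality using the strong convergence theorems of Magee-Puder-van Handel \cite{MPvH} and Chen-Garza-Vargas-van Handel \cite{CGvH}. The use of strong convergence on hyperbolic surfaces through finite rank approximation is due to Hide-Magee \cite{HM}, and a quantitative version is in \cite{HMT}; in those papers the object is the spectral gap.

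\section{Fourier Expansions on the Plane}\label{expansions}

\subsection{Separation of variables}

Write $f\in L^2(\mathbb{H})$ as
$$f(x+iy)=\sqrt{\frac{y}{2\pi}}\int_{\mathbb{R}}F\big(\xi,\log(|\xi|y)\big)e^{i\xi x}d\xi ,$$
so that $\|f\|^2=\iint|F(\xi,u)|^2du\,d\xi$. Let $X=y\partial_x$ and $Z=y\partial_y$. In terms of $F$, with $\pm$ the sign of $\xi$,
$$L=-\partial_u^2+e^{2u},\qquad X=\pm ie^u,\qquad Z=\partial_u+\tfrac12,\qquad U_t=e^{\pm ite^u}.$$
The real functions
$$k_s(u)=\frac{\sqrt{2s\sinh\pi s}}{\pi}K_{is}(e^u)\qquad(s>0)$$
satisfy $k_s''=(e^{2u}-s^2)k_s$. The Kontorovich-Lebedev transform $a\mapsto\int_0^\infty a(s)k_s\,ds$ is unitary from $L^2(0,\infty)$ onto $L^2(\mathbb{R})$, and it turns $-\partial_u^2+e^{2u}$ into multiplication by $s^2$ (see \cite{Tit}).

\subsection{Bounds for the Bessel functions}

\begin{Lemma}\label{Bessel}
Let $P=X^jZ^l$ with $j+l\le m$. For all $s>0$ and $t\in\mathbb{R}$,
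$$\int_{\mathbb{R}}\min(1,|t|e^u)^2\,|Pk_s(u)|^2du\le C(1+s)^{2m}\log\big(2+|t|(1+s)\big).$$
\end{Lemma}

\begin{proof}
For an integer $p\ge1$, formula \cite[6.576.4]{GR} gives
$$I_p:=\int e^{2pu}k_s^2\,du=\frac{2s\sinh\pi s}{\pi^2}\cdot\frac{2^{2p-3}\Gamma(p)^2|\Gamma(p+is)|^2}{\Gamma(2p)} .$$
Hence $I_1=s^2/\pi$ and $I_p\lesssim_p(1+s)^{2p}$. From the differential equation we get, by differentiating and by integrating by parts respectively,
\begin{eqnarray}
k_s'(u)^2+(s^2-e^{2u})k_s(u)^2&=&2\int_u^\infty e^{2v}k_s(v)^2dv\ \le\ \frac{2s^2}{\pi},\label{energy}\\
\int e^{2pu}k_s'^2\,du&\le&(s^2+2p^2)I_p.\label{derivative}
\end{eqnarray}
The equation also lets us write $Pk_s=p_0k_s+p_1k_s'$, where
$$|p_0|\le C(1+s+e^u)^m,\qquad|p_1|\le C(1+s+e^u)^{m-1},$$
and $p_1=0$ if $m=0$.

In the region $e^u\le s/2$, (\ref{energy}) gives $|k_s|\le1$ and $|k_s'|\le s$, so $|Pk_s|\le C(1+s)^m$. The integral of $\min(1,|t|e^u)^2$ over this region is at most $\frac12+\log(2+|t|s)$.

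In the region $e^u>s/2$ we show that $\int|Pk_s|^2\le C(1+s)^{2m}$. Here $\int k_s^2\le4I_1/s^2=4/\pi$. Together with the bound for $I_m$, this handles $p_0k_s$. For $p_1k_s'$ we may assume $m\ge1$. On $s/2<e^u\le1+s$, (\ref{energy}) gives
$$\int k_s'^2\le s^2\log\frac{2(1+s)}{s}+I_1\le C(1+s)^2 .$$
On $e^u>1+s$ we have $|p_1|^2\le Ce^{2mu}(1+s)^{-2}$, and (\ref{derivative}) applies.
\end{proof}

\subsection{Almost invariance along horocycles}

Let $g$ be a bounded, rapidly decreasing function on $[0,\infty)$, and let $w\ge1$. We claim that
\begin{multline}\label{smoothing}
\|(U_t-1)Pg(L)f\|^2\\ \le C\,\langle w(L)f,f\rangle\int_0^\infty\frac{|g(s^2)|^2}{w(s^2)}(1+s)^{2m}\log\big(2+|t|(1+s)\big)ds .
\end{multline}
Write $F(\xi,\cdot)=\int a(\xi,s)k_s\,ds$. By Minkowski's inequality, the norm in $L^2(du)$ of the component of $(U_t-1)Pg(L)f$ at frequency $\xi$ is at most
$$\int_0^\infty|a(\xi,s)|\,|g(s^2)|\,\big\|(e^{\pm ite^u}-1)Pk_s\big\|_{L^2(du)}\,ds .$$
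Apply Lemma~\ref{Bessel} and the Cauchy-Schwarz inequality with weight $w(s^2)$, then square and integrate over $\xi$. This proves (\ref{smoothing}). Lemma~\ref{invariance} is the case $m=0$, $w=1$, $g(s^2)=1_I(s)$.

\section{Integral Against Differential Operators}\label{plane}

\subsection{The average of an operator}

Let $G=PSL(2,\mathbb{R})$, and lift $A$ to $\mathbb{H}$. For $h\in G$ put $A^hf=\big(A(f\circ h^{-1})\big)\circ h$. This depends only on $\Gamma h$, and we define
$$\bar A=\int_{\Gamma\backslash G}A^h\,dh$$
using the Haar probability measure. The operator $\bar A$ is $G$-invariant, and so it is a polynomial in $\Delta$.

Let $A_0=A-\bar A$. Define $a_{jl}\in C^\infty(\Gamma\backslash G)$ by
$$(A_0^hf)(i)=\sum_{j+l\le m}a_{jl}(h)\,(X^jZ^lf)(i).$$
Each $a_{jl}$ has mean zero, because $A_0$ has average zero. For $z=x+iy$ let $b_z\in G$ be the map $\zeta\mapsto y\zeta+x$. These maps preserve $X$ and $Z$, so
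\begin{equation}\label{coefficients}
A_0f(z)=\sum_{j+l\le m}a_{jl}(b_z)\,X^jZ^lf(z).
\end{equation}
If $n_t$ is the translation $\zeta\mapsto\zeta+t$, then $b_zn_t=b_{z+ty}$. So $U_t$ acts on the coefficients in (\ref{coefficients}) by the horocycle flow.

We use the uniform equidistribution of horocycles on a compact quotient, due to Burger \cite{Bu} (see also \cite{FF}). There are $\delta>0$ and $k_0$ such that, for smooth $a$ of mean zero on $\Gamma\backslash G$ and $T\ge1$,
\begin{equation}\label{Burger}
\sup_{h}\Big|\frac1T\int_0^Ta(hn_t)\,dt\Big|\le C\|a\|_{C^{k_0}}T^{-\delta}.
\end{equation}
We also use the elliptic estimate
\begin{equation}\label{elliptic}
\|\psi\|_{H^m}\le C\|(1-\Delta)^{m/2}\psi\|\qquad\text{on }L^2(M,\rho).
\end{equation}
Its constant does not depend on $\rho$, since for even $m$ it follows from interior estimates on a fixed compact subset of $\mathbb{H}$, and for odd $m$ by interpolation. In particular (\ref{main}) holds trivially, for every $\rho$, whenever $\kappa\ge c$.

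\subsection{A spectral cutoff with bounded range}

Fix an even smooth function $\eta_0\ge0$ supported in $[-\frac1{20},\frac1{20}]$, not identically zero. Let $\eta=\eta_0*\eta_0$ and $\hat\eta(s)=\int\eta(t)\cos(st)\,dt$, so that $\hat\eta\ge0$ on $\mathbb{R}$. Given $E$ and $\omega$, put
\begin{eqnarray*}
g(s^2)&=&\hat\eta(s-r)+\hat\eta(s+r)\ =\ 2\int\eta(t)\cos(rt)\cos(st)\,dt,\\
w(s^2)&=&1+\frac{(s^2-E)^2}{\omega^2(1+r)^2}.
\end{eqnarray*}
The spectrum of $L$ on any $L^2(M,\rho)$ corresponds to $s\in[0,\infty)\cup i[0,\frac12]$. On this set $g$ is real, and it has three properties.
\begin{enumerate}
\item[(a)] For every $p$ we have $|g(s^2)|\lesssim_p(1+|Re(s)-r|)^{-p}$.
\item[(b)] On the window $|s^2-E|\le\omega(1+r)$ we have $g\ge c$ and $w\le2$. For $r\ge2$ the bound on $g$ follows from the first formula, since $s$ is real and $|s-r|\le1$. For $r<2$ it follows from the second.
\item[(c)] By finite propagation speed, $g(L)$ acts on every $L^2(M,\rho)$ by one and the same smooth $G$-invariant kernel on $\mathbb{H}$, supported within distance $\frac1{10}$ of the diagonal.
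\end{enumerate}

\subsection{The inequality on the plane}

\begin{Proposition}\label{form}
There is a constant $C_0$ such that, if $\|A\|_{C^{k_0}}\le1$, then every $f\in L^2(\mathbb{H})$ in the domain of $L$ satisfies
$$|\langle A_0\,g(L)f,g(L)f\rangle|\le C_0(1+r)^m\kappa\,\langle w(L)f,f\rangle .$$
\end{Proposition}

\begin{proof}
Normalize $\langle w(L)f,f\rangle=1$, so that $\|f\|\le1$. By (\ref{coefficients}) it suffices to bound $\langle af_1,f_2\rangle$, where
$$a(z)=a_{jl}(b_z),\qquad f_1=X^jZ^lg(L)f,\qquad f_2=g(L)f .$$
By (a) and (\ref{elliptic}), $\|f_1\|\le C(1+r)^m$ and $\|f_2\|\le C$.

Let $T=\omega^{-1/\delta}$. For $0\le t\le T$, property (a) bounds the integral in (\ref{smoothing}) by
$$C(1+r)^{2m}\log\frac{1+r}{\omega}\int_0^\infty\frac{ds}{w(s^2)} .$$
The last integral is $O(\omega)$ if $r\ge2$, since then $|s^2-E|\ge r|s-r|$. It is $O(\sqrt\omega)$ if $r<2$. In both cases we obtain
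$$\|(U_t-1)f_1\|\le C(1+r)^m\kappa,\qquad\|(U_t-1)f_2\|\le C\kappa .$$
Since $U_t$ comes from a measure-preserving map,
$$\langle af_1,f_2\rangle=\langle(U_ta)U_tf_1,U_tf_2\rangle=\langle(U_ta)f_1,f_2\rangle+O\big((1+r)^m\kappa\big).$$
Now average over $t\in[0,T]$. By (\ref{Burger}), the average of $U_ta$ is bounded uniformly by $CT^{-\delta}=C\omega$, and $\omega\le\kappa$.
\end{proof}

{\em Proof of Theorem~\ref{thm plane}:} By (b), any $\psi$ in the window equals $g(L)f$ for some $f$ in the window with $\langle w(L)f,f\rangle\le C\|\psi\|^2$. Apply Proposition~\ref{form}. $\Box$

\section{Passage to Covers and Bundles}\label{transfer}

\subsection{Reduction to Matrices --- A Criterion for QUE}

For a finite sum $x=\sum_\gamma x_\gamma\otimes\gamma$ with $D\times D$ matrices $x_\gamma$, write $\rho(x)=\sum_\gamma x_\gamma\otimes\rho(\gamma)$. We call $D$ the {\bf dimension} of $x$. Inequalities between self-adjoint operators are meant in the sense of quadratic forms.

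\begin{Proposition}\label{criterion}
There is a finite symmetric set $\Sigma\subset\Gamma$, containing $1$ and depending only on $M$, with the following property. Given $m$, $R\ge2$ and $0<\omega_0\le\frac12$, there is a list of at most $CR\omega_0^{-2}$ self-adjoint elements $x$, each supported on $\Sigma$ and satisfying
$$D\le CR^2\omega_0^{-6},\qquad\|x_\gamma\|\le1,\qquad\lambda(x)\le0 .$$
If a unitary representation $\rho$ satisfies $\rho(x)\le\omega_0^3$ for every $x$ in the list, then (\ref{main}) holds on $L^2(M,\rho)$ for all $A$ of order $\le m$, all $r\le R$ and all $\omega\ge\omega_0$.
\end{Proposition}

\begin{proof}
We first treat one operator with $\|A\|_{C^{k_0}}\le1$ and one window $(E,\omega)$. We may assume $\kappa\le1$. Writing $g$ and $w$ for $g(L)$ and $w(L)$, set
$$Y=(1+r)^{-m}\,g^2\,\frac{A_0+A_0^*}{2}\,g^2-C_0\kappa\,g^2w .$$
Both $A_0$ and $w$ are differential operators. So by (c), $Y$ acts on every $L^2(M,\rho)$ by the same $\Gamma$-invariant kernel, supported within distance $1$ of the diagonal. By (a) and (\ref{elliptic}), its norm on each of these spaces is at most $C\omega^{-2}$. Proposition~\ref{form}, applied to $gf$, says that
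$$Y\le0\qquad\text{on }L^2(\mathbb{H}).$$

Fix $\chi\in C_c^\infty(\mathbb{H})$ with $\sum_\gamma\chi(\gamma z)=1$, and a compact Euclidean rectangle $B\subset\mathbb{H}$ whose interior contains the support of $\chi$. Let $e_j$, $j\in\mathbb{Z}^2$, be the orthonormal Fourier basis of $L^2(B,dxdy)$, extended by zero. For $f:\mathbb{H}\to V$ of compact support put
$$\mathcal{E}f(z)=\sum_{\gamma\in\Gamma}\rho(\gamma)^{-1}f(\gamma z).$$
The map $\mathcal{E}:L^2(B;V)\to L^2(M,\rho)$ is bounded uniformly in $\rho$, and $\mathcal{E}(\chi\psi)=\psi$ for every $\psi\in L^2(M,\rho)$.

Let $D$ be the number of $j$ with $|j|\le(1+r)\omega^{-3}$. For $v=(v_j)\in V^D$ put $\Psi v=\mathcal{E}\big(\sum_je_jv_j\big)$. Unfolding gives
$$\langle Y\Psi v,\Psi v\rangle=\sum_{\gamma}\sum_{j,l}\Big(\int_B(Ye_j)(\gamma^{-1}z)\,\overline{e_l(z)}\,\frac{dxdy}{y^2}\Big)\langle\rho(\gamma)v_j,v_l\rangle .$$
The integrals do not depend on $\rho$, and they vanish for $\gamma$ outside a fixed finite set $\Sigma$. Thus there is an element $x$ supported on $\Sigma$ such that, for every $\rho$,
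$$\rho(x)=c\,\omega^2\,\Psi^*Y\Psi .$$
We choose $c$ so that $\|\lambda(x)\|\le1$, which implies $\|x_\gamma\|\le1$. The element $x$ is self-adjoint, and $\lambda(x)\le0$.

Suppose now that $\rho(x)\le\omega^3$, and let $\psi\in\mathcal{W}_\rho(E,\omega)$ be a unit vector. By (b), $\psi=g^2\psi'$ with $\psi'$ in the same window and $\|\psi'\|\le C$. By (\ref{elliptic}), $\|\chi\psi'\|_{H^1}\le C(1+r)$. If $v$ consists of the Fourier coefficients of $\chi\psi'$ with $|j|\le(1+r)\omega^{-3}$, then
$$\|v\|\le C,\qquad\|\psi'-\Psi v\|\le C\omega^3 .$$
Therefore
$$\langle Y\psi',\psi'\rangle\le\langle Y\Psi v,\Psi v\rangle+C\omega^{-2}\omega^3\le C\omega .$$
Since $g^2w\le C$ on the window, we conclude that
$$Re\,\langle A_0\psi,\psi\rangle\le C(1+r)^m(\kappa+\omega)\le C(1+r)^m\kappa .$$
Using the four operators $\pm A$ and $\pm iA$, we get the same bound for $|\langle A_0\psi,\psi\rangle|$.

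It remains to reduce to finitely many windows and operators. For $\omega\ge\frac1{16}$ the estimate (\ref{main}) is trivial. For each $\omega'=2^{-p}\in[\omega_0,\frac12]$, choose $O(R/\omega')$ values $E'\le 2R^2$ so that every $E$ with $r\le R$ has one of them in $[E,E+\frac12\omega'(1+r)]$. If $\omega_0\le\omega<\frac1{16}$, take $\omega'\in[4\omega,8\omega)$ and such an $E'$. Then
$$\mathcal{W}_\rho(E,\omega)\subset\mathcal{W}_\rho(E',\omega'),\qquad\kappa(E',\omega')\le C\kappa(E,\omega).$$
So $O(R/\omega_0)$ windows suffice.

Finally, expand coefficients in Fourier series in finitely many charts. For $k$ large enough, this gives a fixed sequence of operators $A_1,A_2,\ldots$ of order $\le m$, with $\|A_j\|_{C^{k_0}}\le1$, such that every $A$ of order $\le m$ can be written as
$$A=\sum_j\alpha_jA_j,\qquad|\alpha_j|\le Cj^{-2}\|A\|_{C^k}.$$
By (\ref{elliptic}), the terms with $j>1/\omega_0$ contribute at most $C\omega_0\|A\|_{C^k}(1+r)^m\|\psi\|^2$ to (\ref{main}), which is acceptable. We list the elements $x$ belonging to the chosen windows and to $\pm A_j,\pm iA_j$ with $j\le1/\omega_0$.
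\end{proof}

The point of this construction is that $\Sigma$ is fixed, and that the required accuracy $\omega_0^3$ does not involve $R$. The energy enters only through the dimension and the length of the list.

\subsection{Random Covers}

Let $\rho_n$ be the $(n-1)$-dimensional representation attached to a random cover. We use the quantitative strong convergence theorem of Magee, Puder and van Handel \cite[Theorem 6.1]{MPvH}. For a self-adjoint element $x$ of dimension $D$, and $0<\theta\le1$,
\begin{equation}\label{MPvH}
\mathbb{P}\Big[\|\rho_n(x)\|>(1+\theta)\|\lambda(x)\|\Big]\le\frac{C_1D}{n\,\theta^{b}} .
\end{equation}
Here $b$ depends only on the genus, and $C_1$ only on the genus and the largest word length in the support of $x$.

\vspace{.1in}

{\em Proof of Theorem~\ref{thm covers}:} For $x$ in the list of Proposition~\ref{criterion}, put $x'=x+|\Sigma|$. Then $0\le\lambda(x')\le|\Sigma|$. Applying (\ref{MPvH}) to $x'$ with $\theta=\omega_0^3/|\Sigma|$, we find that $\rho_n(x)\le\omega_0^3$ outside an event of probability $CD/(n\omega_0^{3b})$. Summing over the list, the criterion fails with probability at most
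$$CR^3\omega_0^{-8-3b}/n .$$
Take $R=n^{1/3-\epsilon}$ and $\omega_0=n^{-\alpha}$ with $\alpha=\epsilon/(8+3b)$. The bound is then $Cn^{-2\epsilon}$. $\Box$

\subsection{Flat Bundles}

Random unitary matrices tolerate far larger dimensions $D$ than random permutations, but they represent free groups. Following Louder and Magee \cite{LM}, we therefore map $\Gamma$ to a free group first. We need three results.

\begin{enumerate}
\item[(i)] (Louder-Magee \cite{LM}.) There are a finitely generated free group $F$ and constants $C,d$ such that, for every $p\ge1$, some homomorphism $\tau:\Gamma\to F$ is injective on $\Sigma^p$ and sends each element of $\Sigma$ to a word of length at most $Cp^d$.
\item[(ii)] (Haagerup \cite{Ha}.) If $y\in\mathbb{C}[F]$ is supported on words of length at most $q$, then $\|\lambda_F(y)\|\le(q+1)^{3/2}\|y\|_{\ell^2}$, where $\lambda_F$ is the regular representation of $F$.
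\item[(iii)] (A weak form of \cite[Theorem 1.3]{CGvH}; see also \cite{BC}.) Let $\pi_N$ send the generators of $F$ to independent Haar-distributed elements of $U(N)$. If $N$ is large in terms of $F$, and $z$ is self-adjoint, of dimension at most $\exp(N^{1/3})$ and supported on words of length at most $1$, then
$$\mathbb{P}\Big[\|\pi_N(z)\|>(1+N^{-1/4})\|\lambda_F(z)\|\Big]\le\exp(-N^{1/3}).$$
\end{enumerate}

{\em Proof of Theorem~\ref{thm bundles}:} Put
$$\alpha=\frac1{8(16d+7)},\qquad R=\exp(N^\alpha),\qquad\omega_0=N^{-2\alpha},\qquad p=\lceil N^{8\alpha}\rceil .$$
Take $\tau$ from (i), so that the words $\tau(\gamma)$ with $\gamma\in\Sigma$ have length at most $q=\lceil Cp^d\rceil$. Our representation is $\rho=\pi_N\circ\tau$. For large $N$, the list of Proposition~\ref{criterion} has at most $\exp(2N^\alpha)$ elements, each of dimension $D\le\exp(3N^\alpha)$. Fix one of them, $x$, and let $x'=x+|\Sigma|$.

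We first pass from $\Gamma$ to $F$. Apply (ii) to each matrix entry of $\tau(x'^p)$. Since $\tau$ is injective on $\Sigma^p$, it preserves the $\ell^2$ norms of these entries, and so
$$\|\lambda_F(\tau(x'))\|^p\le(pq+1)^{3/2}\Big(\sum_{j,l}\|(x'^p)_{jl}\|_{\ell^2}^2\Big)^{1/2}\le(pq+1)^{3/2}\sqrt D\,\|\lambda(x')\|^p .$$
Taking $p$-th roots gives
\begin{equation}\label{free}
\lambda_F(\tau(x))\le\theta:=CN^{-7\alpha}.
\end{equation}

Next we reduce to words of length $1$. Let $\mathcal{T}$ be the set of final segments of the reduced words $\tau(\gamma)$, $\gamma\in\Sigma$, including the empty word $e$. Then $|\mathcal{T}|\le Cq$, and each $t\ne e$ in $\mathcal{T}$ is $s_tt'$ with $s_t$ a letter and $t'\in\mathcal{T}$. For a unitary representation $\pi$ of $F$ on $V$, and $v=(v_t)_{t\in\mathcal{T}}$ with $v_t\in\mathbb{C}^D\otimes V$, put
\begin{eqnarray*}
S(v)&=&\sum_{t\ne e}\|v_t-\pi(s_t)v_{t'}\|^2,\\
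Q(v)&=&Re\sum_{\gamma\in\Sigma}\langle x_\gamma v_{\tau(\gamma)},v_e\rangle-\theta\|v_e\|^2-N^{1/8}S(v).
\end{eqnarray*}
Then $Q(v)=\langle\pi(z)v,v\rangle$ for a self-adjoint element $z$ of dimension $D|\mathcal{T}|$, independent of $\pi$ and supported on words of length at most $1$. Each $v_t$ occurs in boundedly many terms, so $\|\pi(z)\|\le C_2N^{1/8}$.

By the Cauchy-Schwarz inequality, $\|v_t-\pi(t)v_e\|\le\sqrt{qS(v)}$. For $\pi=\lambda_F$, (\ref{free}) therefore gives
$$Q(v)\le|\Sigma|\sqrt{qS(v)}\,\|v_e\|-N^{1/8}S(v)\le CqN^{-1/8}\|v\|^2 .$$
Apply (iii) to $z+C_2N^{1/8}$. Outside an event of probability $\exp(-N^{1/3})$ we get $\pi_N(z)\le CqN^{-1/8}$. Evaluating on $v_t=\pi_N(t)v_e$, for which $S(v)=0$ and $\|v\|^2=|\mathcal{T}|\,\|v_e\|^2$, we find
$$\rho(x)\le\theta+Cq^2N^{-1/8}\le CN^{-7\alpha}\le\omega_0^3 .$$
This holds for the whole list with probability at least $1-\exp(2N^\alpha-N^{1/3})$, and Proposition~\ref{criterion} applies. $\Box$

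\vspace{.2in}

{\em Proof of Corollary~\ref{cor QUE}:} Let $\Omega_n$ be the event that the conclusion of the theorem holds for all $m\le m(n)$, where $m(n)\to\infty$ slowly enough that $\mathbb{P}(\Omega_n)\to1$. Let $\psi_j$ be an $\omega_j$-quasimode with $\omega_j\log r_j\to0$. Let $\omega_j'$ be the larger of $\sqrt{\omega_j/\log r_j}$ and the smallest width allowed by the theorem. In both theorems we have
$$\omega_j/\omega_j'\to0,\qquad\kappa(r_j^2,\omega_j')\to0 .$$
By the first limit, $\psi_j$ is within $o(1)$ of a unit vector in $\mathcal{W}_{\rho_j}(r_j^2,\omega_j')$, and we replace it by that vector.

The pseudodifferential calculus is local, so its estimates are uniform in $\rho$. Hence, as in the scalar case, along a subsequence $\mu_{\psi_j}$ converges to a probability measure $\mu$, and
$$r_j^{-m}\langle A\psi_j,\psi_j\rangle\to\int_{S^*M}\sigma_A\,d\mu$$
for every $A$ of order $m$ with principal symbol $\sigma_A$. The principal symbol of $\bar A$ on $S^*M$ is the constant $\int\sigma_A\,d\mu_L$. So (\ref{main}) gives $\int\sigma_A\,d\mu=\int\sigma_A\,d\mu_L$. These symbols span a dense subspace of $C(S^*M)$, and hence $\mu=\mu_L$. $\Box$

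\vspace{.1in}

{\em Proof of Corollary~\ref{cor pointwise}:} Let $\Phi(x)=\sum_{y\mapsto x}|\phi(y)|^2$. By (\ref{elliptic}) and the Sobolev embedding, $\|\Phi\|_{C^1}\le C(1+r)^6$. Apply Theorem~\ref{thm covers} with $\epsilon=\frac16$, $m=0$ and $\omega=n^{-\alpha}$, taking for $A$ a non-negative bump function of radius $\varrho$ and integral $1$ centered at $x$. This gives
$$\Big|\Phi(x)-\frac1{Area(M)}\Big|\le C\varrho(1+r)^6+C\varrho^{-k-2}n^{-\alpha/5}.$$
Take $\varrho=n^{-\alpha/(10k+20)}$, and then $\beta$ small. $\Box$

\section{The Logarithmic Threshold}\label{threshold}We now check that $o(1/\log r)$ cannot be relaxed in any of our settings. For the trivial representation the next statement goes back to \cite{Br2, EN}. We give a short proof that works for every $\rho$, using a piece of the plane wave.

\begin{Proposition}\label{scar}
Let $\mathcal{C}\subset M$ be a simple closed geodesic. There is $c>0$ such that the following holds for all $0<\epsilon<1$, all large $R$ and all non-zero unitary representations $\rho$. For some $r=R+O(1)$, there is a unit vector in $\mathcal{W}_\rho(r^2,\epsilon/\log r)$ with mass at least $c\epsilon$ within distance $R^{-1/8}$ of $\mathcal{C}$.
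\end{Proposition}

\begin{proof}
Constants here may depend on $\mathcal{C}$. Conjugate $\Gamma$ so that $\mathcal{C}$ lifts to the imaginary axis, with stabilizer generated by $z\mapsto e^\ell z$. Fix a non-zero $\vartheta\in C_c^\infty(0,1)$ and a unit vector $v\in V$. For $r\in J=[R,R+2\pi/\ell]$ put
$$f_r(x+iy)=y^{1/2+ir}\,\vartheta(x)\,\vartheta\Big(\frac{8\log y}{\log R}-1\Big).$$
This function is supported in the tube of radius $R^{-1/8}$ about the axis, and $\|f_r\|^2\asymp\log R$. Since $y\le R^{1/4}$ on its support, differentiating gives $(L-r^2)f_r=y^{ir}(f'+rf'')$, where $f'$ and $f''$ do not depend on $r$ and
$$\|f'\|^2\le CR\log R,\qquad\|f''\|^2\le C/\log R .$$

For large $R$, only the stabilizer of the axis moves the tube so as to meet itself. Hence, for any compactly supported $f$ in the tube, $\|\mathcal{E}(y^{ir}fv)\|^2$ is a trigonometric polynomial in $e^{ir\ell}$ with constant term $\|f\|^2$. Averaging over $r\in J$, we find an $r$ for which $\psi=\mathcal{E}(f_rv)$ is non-zero and
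$$\|(L-r^2)\psi\|\le C_3\frac{R}{\log R}\|\psi\| .$$

Normalize $\|\psi\|=1$. At least $\frac34$ of the spectral mass of $\psi$ lies in $|L-r^2|\le2C_3R/\log R$. This range is covered by $O(1/\epsilon)$ windows of the required kind, so the projection $\psi'$ of $\psi$ to one of them has $\|\psi'\|^2\ge c\epsilon$. If $\mathcal{U}$ is the $R^{-1/8}$-neighborhood of $\mathcal{C}$, then
$$\|\psi'\|^2=\langle\psi',\psi\rangle\le\|1_{\mathcal{U}}\psi'\| .$$
So $\psi'/\|\psi'\|$ has mass at least $\|\psi'\|^2\ge c\epsilon$ on $\mathcal{U}$.
\end{proof}

The two sides of the threshold have the same origin. A Fourier mode on $\mathbb{H}$ varies along unit pieces of horocycle only where $|\xi|y\gtrsim1$, and it is negligible where $|\xi|y\gg r$. The range in between has length about $\log r$ in the variable $\log y$. A quasimode of order $\omega$ is spread over a length at least of order $1/\omega$. If $1/\omega\lesssim\log r$ it can fit inside this range, and then it can scar. If $1/\omega\gg\log r$, almost all of its mass lies where it is constant along long horocycles.

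As a final remark, the criterion of Proposition~\ref{criterion} applies to the trivial representation as well. It shows that Conjecture~\ref{conj} would follow from upper bounds on the largest eigenvalues of the explicit matrices $\sum_\gamma x_\gamma$. Strong convergence says nothing about the trivial representation, and we have no other way to prove such bounds.

\end{document}
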